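# A Kobayashi–Ochiai Theorem for Moishezon Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the index of a uniruled Moishezon manifold $X$ of dimension $n$ is at most $n+1$. If $-K_X\equiv(n+1)L$ and $h^0(X,L)\ge\max(1,n-2)$, we prove that $X$ is the projective space. No assumption is made on the Picard group or on the nefness of $L$. This establishes Nakamura's conjectures $LM_n$ and $LMP_n$ in every dimension.

In place of the Kodaira Vanishing Theorem we show that, on a uniruled Moishezon manifold, a line bundle numerically equivalent to $\theta K_X$ with $0<\theta<1$ has no cohomology. The proof follows the line bundle through a log minimal model program on a projective modification. A relative form of the argument bounds the dimensions of log canonical centers from below, and this forces the base scheme of every subsystem of $|L|$ to be a reduced complete intersection.

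---

Let $X$ be an $n$-dimensional projective manifold and $L$ an ample line bundle with $-K_X\equiv rL$. By Kobayashi–Ochiai [KO, 1973] we have $r\le n+1$, with equality only for $\mathbb P^n$. Their argument develops that of Hirzebruch–Kodaira [HK, 1957], which, as completed by Yau [Y, 1977], shows that a Kähler manifold homeomorphic to $\mathbb P^n$ is biholomorphic to it. On a Moishezon manifold these arguments break down even when $\operatorname{Pic}(X)=\mathbb Z$, because the big generator may have negative degree on some curves. In his study of this situation Nakamura [N3, 1992] formulated the following conjectures for a Moishezon manifold $X$ of dimension $n$.

- $(MP_n)$ If $X$ is homeomorphic to $\mathbb P^n$, then $X\cong\mathbb P^n$.
- $(LM_n)$ If $\operatorname{Pic}(X)=\mathbb ZL$, $c_1(X)=r\,c_1(L)$ with $r\ge n+1$, and $h^0(X,L)\ge n+1$, then $X\cong\mathbb P^n$.
- $(LMP_n)$ If $X$ is homeomorphic to $\mathbb P^n$ and $L$ is a line bundle with $L^n=1$ and $h^0(X,L)\ge n+1$, then $X\cong\mathbb P^n$.

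In this article we prove the last two conjectures, in a stronger form, and we obtain the bound on the index without any hypothesis on sections.

**Theorem 1.** *Let $X$ be a uniruled Moishezon manifold of dimension $n$, and let $L$ be a line bundle with $-K_X\equiv rL$ for a rational number $r>0$. Then $r\le n+1$. If $r>n$, then $r=n+1$, $X$ is rationally connected, and $\chi(X,L^k)=\binom{n+k}{n}$ for all integers $k$.*

**Theorem 2.** *Let $X$ be a uniruled Moishezon manifold of dimension $n$, and let $L$ be a line bundle with $-K_X\equiv rL$, $r\ge n+1$. If $h^0(X,L)\ge\max(1,n-2)$, then $(X,L)\cong(\mathbb P^n,\mathcal O(1))$.*

In Theorem 2 uniruledness is automatic when $h^0(X,L)\ge2$, since $-K_X$ is then numerically equivalent to a nonzero effective $\mathbb Q$-divisor. Thus Theorem 2 contains $LM_n$. The next statement contains $LMP_n$.

**Corollary.** *Let $X$ be a Moishezon manifold homeomorphic to $\mathbb P^n$. If a generator $L$ of $\operatorname{Pic}(X)\cong\mathbb Z$ satisfies $h^0(X,L)\ge\max(1,n-2)$, then $X\cong\mathbb P^n$.*

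We do not prove $MP_n$ itself. The Corollary reduces it to the existence of $n-2$ independent sections of $L$.

In dimension three, Kollár [Ko, §5.3] and Nakamura [N1] proved $MP_3$. For threefolds with $\operatorname{Pic}(X)=\mathbb Z$ their work also gives the bound $r\le4$, with equality only for $\mathbb P^3$, and no hypothesis on sections is needed. Kollár further treated nef and big $L$ in all dimensions, and he showed by examples that there may be no such line bundle. Nakamura [N2, N3] proved $LM_4$ and $LMP_4$. For general $n$ he needed the additional hypothesis that $n-1$ general members of $|L|$ meet outside the base locus, that is, that the image of $X$ under $|L|$ has dimension at least $n-1$. Andreatta [An] and Bonavero–Takayama [BT] studied Moishezon manifolds which become projective after a single blow-up. The nondeformability of $\mathbb P^n$, proved by Siu [S] using holomorphic vector fields, is a special case of Theorem 2 (cf. (4.3)).

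Our proofs start from a vanishing theorem. For Fano manifolds it is a case of Kodaira's theorem, but here no positivity is required beyond uniruledness.

**Theorem 3.** *Let $X$ be a uniruled Moishezon manifold, and let $M$ be a line bundle with $M\equiv\theta K_X$ for a rational number $0<\theta<1$. Then $H^i(X,M)=0$ for all $i\ge0$.*

To prove it we pass to a projective modification, take the whole exceptional divisor as a boundary, and run a log minimal model program. Each step preserves the cohomology of a suitable rounding of $\theta$ times the log canonical divisor, and that cohomology vanishes on the resulting Mori fiber space. The role of the interval $0<\theta<1$ recalls Hattori's vanishing theorem for manifolds with a circle action [Ha] and the weight conditions in Teleman's quantization theorem [T], although no group action is present here. Theorem 1 follows by counting the zeros of a Hilbert polynomial.

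For Theorem 2 the difficulty is that $L$ may have degree $\le 0$ on components of an intersection of members of $|L|$. The equality $L^n=1$ therefore no longer makes such intersections irreducible. We count instead the zeros of Hilbert polynomials on minimal log canonical centers, as Ambro [A] does on Fano varieties, building on Kawamata [Ka]. In our setting these polynomials could *a priori* vanish identically. We avoid this by proving the required vanishing on the general fiber of the rational quotient of the center, where the constant term is 1.

In §1 we prove Theorem 3. In §2 we deduce Theorem 1 and establish the relative form of the vanishing. In §3 we bound the dimensions of log canonical centers. In §4 we determine the base schemes of subsystems of $|L|$ and complete the proofs of Theorem 2 and the Corollary.

**Table of Contents**

§1 Fractional multiples of the canonical class

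§2 Vanishing over rational quotients

§3 Dimensions of log canonical centers

§4 Linear systems on manifolds of index $n+1$

## §1 Fractional multiples of the canonical class

**(1.1)** A Moishezon manifold $X$ is understood to be compact and connected. It is a smooth proper algebraic space (Artin [Ar]), and results of a local nature will be applied to it in étale charts. By Moishezon [Mo] and Hironaka's resolution, any divisors and ideals on $X$ admit a common log resolution $p:W\to X$ with $W$ projective.

On a manifold, $\equiv$ denotes equality of rational first Chern classes. On a projective variety it denotes numerical equivalence. A class $\alpha$ on $X$ is *pseudoeffective* if $p^*\alpha$ is. If $R$ is a $p$-exceptional $\mathbb Q$-divisor and $p^*\alpha+R$ is pseudoeffective, then so is $\alpha$, as one sees by applying $p^*p_*$. By [BDPP], $X$ is uniruled if and only if $K_X$ is not pseudoeffective. A sheaf is called *acyclic* if all its cohomology groups vanish, including $H^0$.

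For singularities of pairs and the minimal model program we follow [KM]. We use the Kawamata–Viehweg theorem in the following form ([KMM, 1-2-5 and 1-2-6]).

> **(V)** Let $(Y,\Theta)$ be a $\mathbb Q$-factorial klt pair, $\varphi:Y\to Z$ a projective morphism, and $G$ an integral Weil divisor such that $G-(K_Y+\Theta)$ is $\varphi$-nef and $\varphi$-big. Then $R^i\varphi_*\mathcal O_Y(G)=0$ for $i>0$.

We also use the existence of Mori fiber spaces.

> **(M)** Let $(Y,\Delta)$ be a projective $\mathbb Q$-factorial dlt pair with $K_Y+\Delta$ not pseudoeffective. Then some finite sequence of $(K_Y+\Delta)$-negative divisorial contractions and flips ends with a Mori fiber space.

For klt pairs this is [BCHM, Corollary 1.3.3]. For dlt pairs, take $H$ ample and $\varepsilon>0$ small. Then $\Delta+\varepsilon H$ is $\mathbb Q$-linearly equivalent to a klt boundary, and $K_Y+\Delta+\varepsilon H$ is not pseudoeffective. The program for this divisor with scaling of $H$ is also a program for $K_Y+\Delta$.

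**(1.2)** Fix a rational number $0<\theta<1$, and let $(Y,\Delta)$ be a projective $\mathbb Q$-factorial dlt pair. We call an integral Weil divisor $G$ *admissible* if
$$
G\equiv\theta(K_Y+\Delta)-\Phi\qquad\text{for some $\mathbb Q$-divisor $\Phi$ with }0\le\Phi\le\Delta .
$$
Under an extremal contraction, a numerically trivial $\mathbb Q$-divisor is the pull-back of a numerically trivial one. Hence admissibility is preserved by the divisorial contractions and flips in (M), when $G$, $\Delta$ and $\Phi$ are replaced by their birational transforms.

**Proposition 1.** *Let $G$ be admissible, and let $\varphi:Y\to Z$ be the contraction of a $(K_Y+\Delta)$-negative extremal ray.*

*(a) $R^i\varphi_*\mathcal O_Y(G)=0$ for $i>0$.*

*(b) If $\varphi$ is of fiber type, then $\varphi_*\mathcal O_Y(G)=0$.*

*(c) If $\varphi$ is birational, then $\varphi_*\mathcal O_Y(G)=\mathcal O_Z(\varphi_*G)$.*

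*(d) If $\varphi$ is small, with flip $\varphi^+:Y^+\to Z$, then $\varphi^+_*\mathcal O_{Y^+}(G^+)=\mathcal O_Z(\varphi_*G)$ and $R^i\varphi^+_*\mathcal O_{Y^+}(G^+)=0$ for $i>0$.*

*Proof.* (a) Put $\Gamma=\Delta-\Phi$. The divisor
$$
G-(K_Y+\Gamma)\equiv-(1-\theta)(K_Y+\Delta)
$$
is $\varphi$-ample. It remains so when $\Gamma$ is replaced by $(1-\eta)\Gamma$ with $\eta>0$ small. Since $(Y,0)$ is klt and $(Y,\Gamma)$ is lc, the pair $(Y,(1-\eta)\Gamma)$ is klt, and (V) applies.

(b) A contracted curve $C$ through a general point of $Y$ satisfies $\Phi\cdot C\ge0$, so that $G\cdot C<0$. Hence $\mathcal O_Y(G)$ has no nonzero section over the preimage of an open subset of $Z$.

(c) The assertion is clear if $\varphi$ is small. Suppose $\varphi$ contracts the prime divisor $E$, and denote push-forwards to $Z$ by a subscript. Write
$$
K_Y+\Delta=\varphi^*(K_Z+\Delta_Z)+\alpha E,\qquad \Phi=\varphi^*\Phi_Z+\beta E .
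$$
We have $\alpha>0$. Also $\beta\le1$, because $\Phi_Z$ is effective and $\Phi\le\Delta$. Now
$$
G=\varphi^*G_Z+(\theta\alpha-\beta)E,\qquad \theta\alpha-\beta>-1 .
$$
As $G$ is integral, it follows that $G\ge\lfloor\varphi^*G_Z\rfloor$. Thus $\varphi_*\mathcal O_Y(G)\supset\mathcal O_Z(G_Z)$. The opposite inclusion is obvious.

(d) The first assertion holds because $\varphi^+$ is small. For the second, take a sufficiently ample divisor $H$ on $Z$ and a general effective $\mathbb Q$-divisor
$$
A\sim_{\mathbb Q}\varphi^*H-(K_Y+\Delta)
$$
such that $(Y,\Delta+A)$ is lc. Since $K_Y+\Delta+A$ is a pull-back from $Z$, the pair $(Y^+,\Delta^++A^+)$ has the same discrepancies, and so is lc. Over $Z$ we have $A^+\equiv-(K_{Y^+}+\Delta^+)$, whence
$$
G^+\equiv_Z K_{Y^+}+\Gamma^++(1-\theta)A^+ .
$$
Since $\rho(Y^+/Z)=1$ and $A^+\not\equiv_Z0$, there is $\lambda\in\mathbb Q$ with $\Gamma^+\equiv_Z\lambda A^+$. Put
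$$
\Theta=(1-\eta)\Gamma^++(1-\theta+\eta\lambda)A^+ .
$$
Then $G^+\equiv_ZK_{Y^+}+\Theta$. Because $0<\theta<1$, for small $\eta>0$ we have
$$
0\le\Theta\le(1-\eta)(\Delta^++A^+).
$$
As $(Y^+,0)$ is klt, so is $(Y^+,\Theta)$. A relatively numerically trivial divisor is relatively nef and big for the birational morphism $\varphi^+$, so (V) applies. ∎

**Proposition 2.** *If $K_Y+\Delta$ is not pseudoeffective, then $\mathcal O_Y(G)$ is acyclic for every admissible $G$.*

*Proof.* Run the program (M). By Proposition 1 (a), (c), (d) and the Leray spectral sequence, the birational steps do not change the cohomology of the transform of $G$. On the final Mori fiber space this cohomology vanishes by (a) and (b). ∎

**(1.3)** *Proof of Theorem 3.* Let $p:W\to X$ be a modification with $W$ smooth and projective, whose reduced exceptional divisor $\Delta_W=\sum F$ has simple normal crossings. Write
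$$
K_W+\Delta_W=p^*K_X+\sum a_FF ,
$$
where the $a_F$ are positive integers. By (1.1) this divisor is not pseudoeffective.

Put $N=\sum\lfloor\theta a_F\rfloor F$. Then $p^*M+N$ is admissible, with $\Phi=\sum\{\theta a_F\}F$, and it is acyclic by Proposition 2. We have
$$
0\le N\le\sum(a_F-1)F=K_{W/X}.
$$
Since $Rp_*\mathcal O_W(K_{W/X})=\mathcal O_X$, the composite
$$
\mathcal O_X\to Rp_*\mathcal O_W(N)\to Rp_*\mathcal O_W(K_{W/X})
$$
is an isomorphism. Tensoring with $M$, we find that $H^i(X,M)$ is a direct summand of $H^i(W,p^*M+N)=0$. ∎

## §2 Vanishing over rational quotients

**(2.1)** Let $S$ be an integral proper algebraic space and $T$ a projective variety. An *almost holomorphic map* $t:S\dashrightarrow T$ is a proper surjective morphism $S^\circ\to T^\circ$ between dense open subsets. We freely shrink $T^\circ$, replacing $S^\circ$ by its preimage.

A projective manifold has a *rational quotient* ([C], [KoMM]). This is an almost holomorphic map with smooth rationally connected general fibers, whose target is not uniruled [GHS]. The target may be a point. We need two results of Hacon–McKernan [HM].

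> **(H1)** If $(Y,\Theta)$ is klt and $\psi:Y\to Y'$ is a projective morphism with connected fibers such that $-(K_Y+\Theta)$ is $\psi$-ample, then the fibers of $\psi$ are rationally chain connected.
>
> **(H2)** If $(Y,\Theta)$ is klt, then the fibers of any resolution of $Y$ are rationally chain connected.

**Lemma 1.** *Let $\psi:S\to S'$ be a morphism of integral proper algebraic spaces, with $\psi_*\mathcal O_S=\mathcal O_{S'}$ and with rationally chain connected fibers. Let $t:S\dashrightarrow T$ be almost holomorphic, with $T$ not uniruled. After shrinking $T^\circ$, we have $S^\circ=\psi^{-1}(S'^\circ)$ for an open subset $S'^\circ\subset S'$, and $t=t'\circ\psi$ for a proper morphism $t':S'^\circ\to T^\circ$.*

*Proof.* We may assume that $T^\circ$ is affine. A very general point $\tau\in T^\circ$ lies on no rational curve in $T$. Hence a rational curve meeting $t^{-1}(\tau)$ is contained in it, and the same follows for a fiber of $\psi$. The closed set
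$$
t\bigl(S^\circ\cap\psi^{-1}\psi(S\setminus S^\circ)\bigr)\subset T^\circ
$$
is therefore a proper subset. A fiber of $\psi$ which meets the preimage of its complement lies in $S^\circ$. Being complete and connected, such a fiber is mapped to a point of the affine variety $T^\circ$. Over the complement, $t$ thus descends to a morphism $t'$, because $\psi_*\mathcal O_S=\mathcal O_{S'}$. Since $t$ is proper and $\psi$ is surjective, $t'$ is proper. ∎

**(2.2)** *Proof of Theorem 1.* By Lemma 1 and (H2), the rational quotient of a projective modification of $X$ descends to an almost holomorphic map on $X$. Its general fiber $F$ is a rationally connected Moishezon manifold, of positive dimension because $X$ is uniruled. It satisfies $-K_F\equiv rL|_F$.

The polynomial $P(k)=\chi(F,L^k)$ has degree at most $\dim F$, and $P(0)=1$. By Theorem 3, $P(-j)=0$ for every integer $j$ with $0<j<r$. Hence
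$$
r-1\le\lceil r\rceil-1\le\dim F\le n .
$$
If $r>n$, then $F=X$ and $P(k)=\binom{n+k}{n}$. Comparing the two leading coefficients with the Riemann–Roch formula gives $L^n=1$ and $r=n+1$. ∎

**(2.3)** The next statement is a form of Proposition 2 on a component of the boundary, relative to a non-uniruled base.

**Proposition 3.** *Let $W$ be a projective manifold and $\Delta$ a boundary with simple normal crossing support, such that $K_W+\Delta$ is not pseudoeffective. Let $S$ be a component of $\lfloor\Delta\rfloor$, and let $G$ be a divisor such that both $G$ and $G-S$ are admissible. Let $t:S\dashrightarrow T$ be almost holomorphic, with $T$ not uniruled. Then, after shrinking $T^\circ$,*
$$
R^it_*\mathcal O_{S^\circ}(G)=0\qquad\text{for all }i\ge0 .
$$

*Proof.* Run the program (M). Let $(Y,\Delta_Y)$ be a model on which $S$ has not been contracted, and let $S_Y$ and $G_Y$ be the transforms of $S$ and $G$. Define a coherent sheaf on $S_Y$ by
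$$
\mathcal Q_Y=\mathcal O_Y(G_Y)/\mathcal O_Y(G_Y-S_Y).
$$
We show by induction that $t$ induces an almost holomorphic map $t_Y:S_Y\dashrightarrow T$, and that $R^it_{Y*}\mathcal Q_Y\cong R^it_*\mathcal O_{S^\circ}(G)$ over a dense open subset of $T$. For $Y=W$ there is nothing to prove.

Let $\varphi:Y\to Z$ be the next extremal contraction, and let $\psi:S_Y\to S':=\varphi(S_Y)$ be its restriction. The proof of Proposition 1 (a), with $\theta=0$ and $\Phi=S_Y$, gives $R^1\varphi_*\mathcal O_Y(-S_Y)=0$. Hence $\psi_*\mathcal O_{S_Y}=\mathcal O_{S'}$.

For small $\eta>0$ the pair $\bigl(Y,\,S_Y+(1-\eta)(\Delta_Y-S_Y)\bigr)$ is plt, and the negative of its log canonical divisor is $\varphi$-ample. By adjunction and (H1), the fibers of $\psi$ are rationally chain connected. Lemma 1 now gives $t_Y=t'\circ\psi$, with $t':S'\dashrightarrow T$ almost holomorphic.

We apply Proposition 1 to both $G_Y$ and $G_Y-S_Y$. There are two cases.

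(i) *$\varphi$ is birational and does not contract $S_Y$.* Then
$$
R\varphi_*\mathcal Q_Y=\mathcal O_Z(\varphi_*G_Y)/\mathcal O_Z(\varphi_*G_Y-S').
$$
If $\varphi$ is divisorial, the right-hand side is $\mathcal Q_Z$, and we take $t_Z=t'$. If $\varphi$ is small, the right-hand side also equals $R\varphi^+_*\mathcal Q_{Y^+}$, and we take $t_{Y^+}=t'\circ\varphi^+$. In either event the induction continues.

(ii) *$\varphi$ is of fiber type, or $\varphi$ is divisorial with exceptional divisor $S_Y$.* Then the inclusion $\varphi_*\mathcal O_Y(G_Y-S_Y)\subset\varphi_*\mathcal O_Y(G_Y)$ is an equality, by (b) or (c), and the higher direct images vanish by (a). Thus $R\varphi_*\mathcal Q_Y=0$, and so $Rt_{Y*}\mathcal Q_Y=0$.

Case (ii) occurs after finitely many steps, which proves the proposition. ∎

## §3 Dimensions of log canonical centers

**(3.1)** Let $X$ be a Moishezon manifold and $\Delta$ an effective $\mathbb Q$-divisor such that $(X,\Delta)$ is lc. An *lc center* is the image in $X$ of a divisor of log discrepancy zero. We use the following facts, applied in affine étale charts ([Ka, §1], [FG, Theorem 7.2]).

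> **(C)** The intersection of two lc centers is a union of lc centers. A minimal lc center is normal, and locally it carries a boundary with which it forms a klt pair. In particular it has rational singularities.

**Proposition 4.** *Let $X$ be a uniruled Moishezon manifold with $-K_X\equiv rL$, where $L$ is a line bundle and $r>0$. Let $\Delta\equiv cL$ be an effective $\mathbb Q$-divisor with $c<r$, such that $(X,\Delta)$ is lc. Let $Z$ be a minimal lc center and $q:\widetilde Z\to Z$ a resolution with $\widetilde Z$ projective. Then the general fiber of the rational quotient of $\widetilde Z$ has dimension at least $r-c-1$. In particular, every lc center of $(X,\Delta)$ has dimension at least $r-c-1$.*

For the proof, fix a log resolution $p:W\to X$ of $\Delta$ and of the ideal $\mathcal I_Z$, with $W$ projective. We choose it so that some divisor of log discrepancy zero on $W$ has image $Z$.

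Let $F$ run over the $p$-exceptional prime divisors and the components of the strict transform of $\Delta$. Write
$$
K_W=p^*(K_X+\Delta)+\sum(a_F-1)F,\qquad p^*\Delta=\sum e_FF,\qquad \mathcal I_Z\mathcal O_W=\mathcal O_W\Bigl(-\sum b_FF\Bigr).
$$
We have $a_F\ge0$ for all $F$. Moreover $e_F>0$ if $a_F=0$, and $a_F<1$ if $F$ is not exceptional.

**(3.2)** The usual perturbation of $\Delta$ by an ample divisor is not available on $X$. It suffices, however, to perturb relative to $p$.

**Lemma 2.** *Given $0<\theta<1$, there is a divisor $S$ among the $F$ with $a_S=0$ and $p(S)=Z$, such that for*
$$
N=\sum_{F\ \mathrm{exceptional}}\lfloor\theta a_F\rfloor F
$$
*the natural map $\mathcal O_Z\to Rp_*\mathcal O_S(N)$ has a left inverse in the derived category of $X$.*

*Proof.* The divisor $-\sum b_FF$ is $p$-nef. If $H$ is ample on $W$, then $H-p^*p_*H$ is exceptional and $p$-ample. We can therefore find rational numbers $\gamma_F$, arbitrarily close to the $b_F$, such that $-\sum\gamma_FF$ is $p$-ample.

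After a further small perturbation, the maximum $\mu$ of $\gamma_F/e_F$ over the $F$ with $a_F=0$ is attained by exactly one divisor $S$. Some such $F$ has $b_F>0$, so $b_S>0$ if the $\gamma_F$ are close enough to the $b_F$. Thus $p(S)\subset Z$, and $p(S)=Z$ by minimality.

For a small rational $\eta>0$ put
$$
a'_F=a_F+\eta(\mu e_F-\gamma_F),\qquad B=\sum(a'_F-1)F .
$$
Then $a'_S=0$. For $F\ne S$ we have $a'_F>\theta a_F\ge0$, and also $a'_F<1$ if $F$ is not exceptional. Consequently
$$
N'=\sum_{F\ne S}\bigl(\lceil a'_F\rceil-1\bigr)F
$$
is effective and exceptional, and $N\le N'$.

Relative to $p$ we have $B-K_W\equiv-\eta\sum\gamma_FF$, which is $p$-ample. Hence $B+\varepsilon S-K_W$ is also $p$-ample for small $\varepsilon>0$. Since
$$
\lceil B\rceil=N'-S,\qquad\lceil B+\varepsilon S\rceil=N',
$$
it follows from (V) that $\mathcal O_W(N'-S)$ and $\mathcal O_W(N')$ have no higher direct images under $p$. Their direct images are $\mathcal I_Z$ and $\mathcal O_X$ respectively. Therefore $Rp_*\mathcal O_S(N')=\mathcal O_Z$, and the inclusion $\mathcal O_S(N)\subset\mathcal O_S(N')$ induces the required left inverse. ∎

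**(3.3)** *Proof of Proposition 4.* By (C) and (H2), the fibers of $q$ are rationally chain connected. By Lemma 1, the rational quotient $\widetilde Z\dashrightarrow T$ descends to an almost holomorphic map $t:Z\dashrightarrow T$.

Let $\widetilde Z_\tau$ be a general fiber of the rational quotient, and put $P(k)=\chi(\widetilde Z_\tau,q^*L^k)$. This is a polynomial of degree at most $\dim\widetilde Z_\tau$, and $P(0)=1$ because $\widetilde Z_\tau$ is rationally connected. Since $Z$ has rational singularities,
$$
P(k)=\sum_i(-1)^i\operatorname{rank}R^it_*\bigl(L^k|_{Z^\circ}\bigr).\tag{1}
$$

Let $j$ be an integer with $0<j<r-c$, and put $\theta=j/(r-c)$, so that $-jL\equiv\theta(K_X+\Delta)$. Let $\Delta_W$ be the sum of the strict transform of $\Delta$ and the reduced exceptional divisor of $p$. Then
$$
K_W+\Delta_W=p^*(K_X+\Delta)+\sum_{F\ \mathrm{exceptional}}a_FF .
$$
This divisor is not pseudoeffective, since $K_X+\Delta\equiv\frac{r-c}{r}K_X$.

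Take $S$ and $N$ as in Lemma 2, and put $G=-j\,p^*L+N$. We have
$$
G\equiv\theta(K_W+\Delta_W)-\Phi,\qquad\Phi=\sum_{F\ \mathrm{exceptional}}\{\theta a_F\}F .
$$
The divisor $S$ has coefficient 1 in $\Delta_W$ and coefficient 0 in $\Phi$. Thus both $G$ and $G-S$ are admissible.

Proposition 3, applied to $t\circ p:S\dashrightarrow T$, shows that all direct images of $\mathcal O_S(G)$ vanish over a dense open subset of $T$. By Lemma 2 and the projection formula, $L^{-j}|_Z$ is a direct summand of $Rp_*\mathcal O_S(G)$. Hence all $R^it_*(L^{-j}|_{Z^\circ})$ vanish generically, and $P(-j)=0$ by (1).

The nonzero polynomial $P$ thus has at least $\lceil r-c\rceil-1$ zeros, which gives $\dim\widetilde Z_\tau\ge r-c-1$. The last assertion follows because every lc center contains a minimal one. ∎

## §4 Linear systems on manifolds of index $n+1$

**(4.1)** Let $X$ be a uniruled Moishezon manifold of dimension $n$ with $-K_X\equiv(n+1)L$. For a subspace $V\subset H^0(X,L)$ we denote by $B_V$ the scheme of common zeros of $V$.

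**Proposition 5.** *Suppose that $\dim V=k\ge1$ and $B_V\ne\emptyset$. Then $k\le n$, and $B_V$ is reduced of pure codimension $k$. Its irreducible components are pairwise disjoint. Each of them is normal, has rational singularities, and has a rationally connected resolution.*

*Proof.* We first record a local fact. Let $(R,\mathfrak m)$ be the local ring of a smooth variety at the generic point of a subvariety of codimension $d$, and let $0\ne\mathfrak a\subset\mathfrak m$ be an ideal. Then
$$
\operatorname{lct}(\mathfrak a)\le d,\quad\text{with equality only if }\mathfrak a=\mathfrak m.\tag{2}
$$
Indeed $\operatorname{lct}(\mathfrak m)=d$. If $\mathfrak a\ne\mathfrak m$, then $\mathfrak a\subset(x_1,\dots,x_{d-1},x_d^2)$ for a suitable regular system of parameters, and the latter ideal has threshold $d-\frac12$.

Let now $\mathfrak a$ be the ideal of $B_V$, and let $c\le n$ be its log canonical threshold. Take general members $D_1,\dots,D_m$ of $|V|$ with $m>c$, and put $\Delta=\frac cm\sum D_i\equiv cL$. Then $(X,\Delta)$ is lc. Its lc centers are the centers of the divisors computing $\operatorname{lct}(\mathfrak a)$, and they lie in $B_V$.

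Let $Z$ be any lc center. Proposition 4 gives $\operatorname{codim}Z\le c$, and (2) gives $c\le\operatorname{codim}Z$. Hence
$$
\operatorname{codim}Z=c,\qquad\mathfrak a=\mathcal I_Z\ \text{near a general point of }Z.\tag{3}
$$
In particular $c$ is an integer, $1\le c\le k$, and all lc centers are minimal. By (C) they are pairwise disjoint.

We now argue by induction on $k$, and claim that $c=k$. This is clear for $k=1$. Suppose $c<k$. Choose an lc center $Z$ and a general point $z\in Z$. By (3), the differentials at $z$ define a surjection of $V$ onto the conormal space of $Z$ at $z$, tensored with $L_z$. Let $V'\subset V$ be the preimage of a hyperplane in that space.

We have $\dim V'=k-1\ge c$ and $Z\subset B_{V'}$. By the induction hypothesis, $B_{V'}$ is reduced of pure codimension $k-1$, with disjoint components. It follows that $k-1=c$, and that $B_{V'}=Z$ as schemes near $z$. The differentials of the elements of $V'$ then span the conormal space at $z$, contrary to the choice of $V'$. This proves the claim.

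Every component of $B_V$ has codimension at most $k$ by Krull's theorem, and at least $c=k$ by (2). So $B_V$ is a complete intersection, and in particular it is Cohen–Macaulay. By the equality case of (2) it is generically reduced, hence reduced, and each component is an lc center. The remaining assertions follow from (3), (C) and Proposition 4, since $(n+1)-c-1=n-k$ is the dimension of each component. ∎

**(4.2)** *Proof of Theorem 2.* By Theorem 1 we have $r=n+1$ and $\chi(X,L)=n+1$. Moreover $X$ is rationally connected, so $H^i(X,\mathcal O_X)=0$ for $i>0$. By Theorem 3, the line bundles $L^{-1},\dots,L^{-n}$ are acyclic.

We first show that $h^0(X,L)\ge n+1$. Suppose that $V=H^0(X,L)$ has dimension $k\le n$, and put $B=B_V$. Consider the Koszul complex
$$
0\to\Lambda^kV\otimes L^{-k}\to\cdots\to V\otimes L^{-1}\to\mathcal O_X\to\mathcal O_B\to0 .
$$
It is exact: this is automatic if $B=\emptyset$, and otherwise it follows from Proposition 5. Hence $H^0(B,\mathcal O_B)=\mathbb C$. Thus $B$ is nonempty and connected. By Proposition 5 it is irreducible, of dimension $n-k\le2$.

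Tensoring the complex with $L$, we find that $H^0(X,L)\to H^0(B,L)$ is surjective and that $\chi(B,L)=n+1-k>0$. All sections of $L$ vanish on $B$, so $H^0(B,L)=0$. This forces $\dim B=2$ and $H^2(B,L)\ne0$.

By adjunction $K_B\equiv-3L$. By Serre duality $K_B-L\equiv\frac43K_B$ is effective. As $B$ is Gorenstein with rational singularities, it is canonical. The canonical class of a resolution of $B$ is therefore pseudoeffective. This is impossible, because the resolution is rationally connected.

We may thus choose a subspace $V\subset H^0(X,L)$ of dimension $n+1$. By Proposition 5 it has no base points, so it defines a morphism $f:X\to\mathbb P^n$ with $f^*\mathcal O(1)=L$. Each scheme-theoretic fiber of $f$ is of the form $B_{V'}$ for an $n$-dimensional subspace $V'\subset V$. By Proposition 5 it is finite and reduced. Hence $f$ is unramified. Since $X$ is a compact manifold of dimension $n$, the map $f$ is a covering. As $\mathbb P^n$ is simply connected, $f$ is an isomorphism. ∎

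**(4.3)** *Proof of the Corollary.* Hodge decomposition and Hodge symmetry hold on a Moishezon manifold. Since all Betti numbers of $X$ are at most 1, we get $h^{0,i}=h^{i,0}=0$ for $i>0$. Thus $\operatorname{Pic}(X)=H^2(X,\mathbb Z)$, $\chi(\mathcal O_X)=1$ and $h^0(K_X)=0$.

Write $-K_X=rL$. Since $L$ has a nonzero section and $K_X$ has none, we have $r>0$, and $X$ is uniruled.

We now use the computation of [HK]. Put $h=c_1(L)$, so that $h^n=\pm1$. By the topological invariance of $w_2$ and of the rational Pontryagin classes (Novikov [No]), we have $r\equiv n+1\pmod2$ and $p(X)=(1+h^2)^{n+1}$. The Riemann–Roch formula gives
$$
1=\chi(\mathcal O_X)=\int_Xe^{rh/2}\Bigl(\frac{h/2}{\sinh(h/2)}\Bigr)^{n+1}=\pm\binom{(r+n-1)/2}{n}.
$$
The upper entry of the binomial coefficient is a positive integer, so it must be at least $n$. Hence $r\ge n+1$, and Theorem 2 applies. ∎

**Remarks.**

(a) Let $\mathcal X$ be a smooth family of compact complex manifolds over the disk, with $X_t\cong\mathbb P^n$ for $t\ne0$. The class of the relative anticanonical bundle is divisible by $n+1$ in $H^2(\mathcal X,\mathbb Z)$, so this bundle has an $(n+1)$-st root $L$. By semicontinuity, $h^0(X_0,L^k)\ge\binom{n+k}{n}$ for $k\ge0$. Hence $X_0$ is Moishezon, and Theorem 2 gives $X_0\cong\mathbb P^n$. This recovers Siu's theorem [S] without the use of vector fields.

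(b) For a uniruled Moishezon manifold of index $n+1$, Theorem 1 gives $\chi(X,L)=n+1$ unconditionally. If such a manifold is not $\mathbb P^n$, then by Theorem 2 the bundle $L$ has nonzero cohomology in some positive even degree. Since $L\equiv-K_X/(n+1)$ lies outside the range of Theorem 3, our method does not exclude this possibility.
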